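\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmpl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\M}{\operatorname{M}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dd}{\mathrm d}
\newcommand{\ot}{\otimes}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Matrix algebras without a finite basis of identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

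\begin{abstract}
For each prime $p$ and all sufficiently large $n$, the polynomial identities of $n\times n$ matrices over an infinite field of characteristic $p$ have no finite basis. In fact they have no basis in boundedly many variables. The same holds for the ring $\M_n(\Z)$. We study the identities of matrices through weighted quivers, and show that a suitable quiver makes them simulate a prescribed system of linear relations. The system we choose detects the de Rham cohomology of affine space in characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An associative algebra is {\bf finitely based} if its polynomial identities all follow from finitely many of them. Kemer \cite{Ke} solved Specht's problem by proving that every algebra of characteristic $0$ is finitely based, and finite rings are finitely based by Kruse \cite{Kr} and L'vov \cite{L}. Over infinite fields of characteristic $p$ there are the counterexamples of Belov \cite{B1}, Grishin \cite{G} and Shchigolev \cite{Sh}. These necessarily use infinitely many variables, since Specht's problem has a positive solution in the affine case \cite{B2,BRV2}. The full quivers of Belov-Kanel, Rowen and Vishne \cite{BRV1} were introduced as a foundation for that solution.

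The counterexamples are varieties defined by specially chosen identities, and they leave open the most basic case: is the matrix algebra $\M_n(F)$ finitely based when $F$ is infinite of characteristic $p$? Koshlukov \cite{Ko} gave a finite basis for $n=2$ and $p$ odd. For $n=p=2$ the Lie algebra of matrices is not finitely based \cite{VL}, and the associative question is recorded as open in \cite{S}; see also the survey \cite{Dr}. Even the existence of a finite dimensional associative algebra that is not finitely based is listed as open in \cite{BCD}. We show that the answer is negative for matrix algebras, in every positive characteristic.

\begin{thm}[cf.~Theorem~\ref{main}]
For every prime $p$ there is a number $n_0(p)$ with the following property. If $n\ge n_0(p)$ and $F$ is an infinite field of characteristic $p$, then the identities of $\M_n(F)$ do not follow from those in any bounded number of variables. In particular, $\M_n(F)$ is not finitely based.
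\end{thm}

The identities responsible for this have integer coefficients, so we also obtain the following.

\begin{thm}[cf.~Corollary~\ref{domains}]
The ring $\M_n(\Z)$ is not finitely based for $n\ge n_0(2)$. For an infinite integral domain $R$, the $R$-algebras $\M_n(R)$ are all finitely based if and only if $R$ contains $\Q$.
\end{thm}

Our number $n_0(p)$ is explicit but very large. The method says nothing about small $n$, and in particular does not decide the case $n=p=2$.

Let us describe the proof. A full quiver in the sense of \cite{BRV1} describes an algebra by its Peirce decomposition, together with linear relations among the components, called {\it gluing}. A matrix algebra has no gluing. On the other hand, it has many Peirce decompositions, and its identities must hold for all of them at once. We record these decompositions by a quiver with weighted vertices. Proposition~\ref{lift} shows that every relation common to the representations of total size at most $n$ comes from an ordinary identity of $\M_n$.

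The new ingredient is a way of prescribing these common relations. A polynomial is a combination of words. So a way of routing a path through the vertices cannot occur in a polynomial if it leaves a closed loop, since the loop would be a trace. Together with the weights, this lets us forbid chosen routings, and then impose any linear system over the group ring of a symmetric group. By Cramer's rule, such systems can express multiplication of $p\times p$ matrices. We use this to express the equation
$$\sum_i[f_i,g_i]\equiv 0 \quad\text{modulo the consequences of } [[x,y],z].$$
A solution yields a closed differential form $\sum f_i\,\dd g_i$. The cohomology classes of these forms have unbounded degree, and substitutions cannot raise that degree.

This last fact is the mechanism of the counterexamples in \cite{B1,G,Sh}, and of the infinite generation of the central polynomials of the Grassmann algebra \cite{BKKS,BR}. We prove it in the form we need. The use of a diagonalized generic matrix in Section~\ref{s:quivers} goes back to Formanek \cite{F}, and the use of alternating variables to absorb matrix operations to Razmyslov \cite{R}. Our encoding of linear equations by arrays with prescribed zeros and line sums resembles that of De Loera and Onn \cite{DO}. Apart from standard algebra, the proof of Theorem~\ref{main} relies on just one quoted result, Theorem~\ref{zubkov}.

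Free algebras have a unit, and substitutions may have constant terms. The conclusions for varieties without unit follow a fortiori. We write $[m]=\{1,\dots,m\}$.

\section{Review of trace algebras and differential forms}

Throughout, $F$ is an infinite field of characteristic $p$ and $Y=\{y_0,y_1,\dots\}$. A {\bf substitution} is an endomorphism of $F\fr Y$.

\subsection{The trace algebra}

Let $\cC$ be the algebra generated by generic $p\times p$ matrices $y_i$ and by the coefficients of the characteristic polynomials of the elements of $F\fr Y$. Its presentation is due to Donkin \cite{Do} and Zubkov \cite{Z}; for the formulation by polynomial laws see \cite{Va,DP}.

\begin{thm}\label{zubkov}
Let $\psi:F\fr Y\to\cG$ be a homomorphism of algebras. Let $D$ be a multiplicative homogeneous polynomial law of degree $p$ from $F\fr Y$ to the center of $\cG$, with $D(1)=1$, and put $\chi_f(t)=D(t-f)$. If $\chi_f(\psi(f))=0$ for all $f$, then $\psi$ extends to a homomorphism $\cC\to\cG$ which carries the characteristic polynomial of $f$ to $\chi_f$.
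\end{thm}

\subsection{Differential forms}

Let $\Omega$ be obtained from the exterior algebra on $\xi_0,\xi_1,\dots$ by adjoining elements $y_i$ subject to
$$[y_i,\xi_j]=0,\qquad [y_i,y_j]=\xi_i\xi_j .$$
By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials in the $y_i$ are a base of $\Omega$ over the exterior algebra. There is an odd derivation $\dd$ with $\dd y_i=\xi_i$ and $\dd\xi_i=0$, which acts on ordered monomials as the usual de Rham differential. (This is the Fedosov product on forms, cf.~\cite{FS}; for $p=2$ compare \cite{Ve}.) Let $\cG$ be the even part of $\Omega$ if $p$ is odd, and $\cG=\Omega$ if $p=2$. For $a\in\cG$ put
$$c(a)=a^{p-1}\dd a,\qquad D(a)=\begin{cases}a^p& p\text{ odd},\\ a^2+a\,\dd a& p=2.\end{cases}$$

\begin{lem}\label{psi}
We have $[a,b]=\dd a\,\dd b$ and $[[a,b],b']=0$ in $\cG$. The map $y_i\mapsto y_i$ extends to a homomorphism $\psi:\cC\to\cG$. Substitutions act on $\cC$ and on $\Omega$, commuting with $\psi$ and $\dd$.
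\end{lem}

\begin{proof}
For a word $f$ in $Y$ we have $[f,y_j]=\dd f\,\xi_j$. Hence closed elements commute with the $y_j$, and so supercommute with all of $\Omega$. Therefore $b\mapsto[a,b]$ and $b\mapsto\dd a\,\dd b$ are both derivations of $\cG$. They agree on generators, so they are equal. Thus commutators are central, and $(\dd a)^2=[a,a]=0$. It follows that $c(a)$ and $D(a)$ are closed, and $D(a)$ is central.

For odd $p$, since $[a,b]$ is central with square $0$,
$$(ab)^p=a^pb^p-\tbinom p2a^{p-1}b^{p-1}[a,b]=a^pb^p .$$
Also $D(t-a)=t^p-D(a)$. For $p=2$,
$$D(ab)=a^2b^2+ab\,\dd a\,\dd b+ab^2\dd a+a^2b\,\dd b=D(a)D(b),$$
and $D(t-a)=t^2+t\,\dd a+D(a)$. These computations persist under extension of scalars, and in both cases $a$ is a root of its polynomial. So Theorem~\ref{zubkov} gives $\psi$.

A substitution $y_i\mapsto f_i$ acts on $\Omega$ by $y_i\mapsto\psi(f_i)$ and $\xi_i\mapsto\dd\psi(f_i)$; we have just checked the defining relations. It commutes with $\dd$, hence with $D$, hence with $\psi$.
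\end{proof}

The cohomology ring of $(\Omega,\dd)$ has the usual base, consisting of the products of powers of the $y_i^p$ with distinct $c(y_i)$. Thus it is the tensor product of the polynomial ring on the $D(y_i)$ and the exterior algebra on the $c(y_i)$. We grade it by $\deg D(y_i)=0$ and $\deg c(y_i)=1$, and call this the {\bf Cartier degree}.

\begin{lem}\label{cartier}
Substitutions preserve the Cartier degree. Consequently, if a closed form involves at most $\nu$ indices, then the class of any of its images under substitution has no component of Cartier degree greater than $\nu$.
\end{lem}

\begin{proof}
It is enough to show that $D(f)$ has degree $0$ and $c(f)$ has degree $1$ for every polynomial $f$ in the $y_i$. This follows from $D(1)=1$, $c(1)=0$, homogeneity under scalars, and the following identities in cohomology:
\begin{align*}
D(f+g)&=D(f)+D(g), & D(fg)&=D(f)D(g),\\
c(f+g)&=c(f)+c(g), & c(fg)&=D(f)c(g)+D(g)c(f).
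\end{align*}
Multiplicativity of $D$ was proved above. Additivity is Jacobson's formula for odd $p$; for $p=2$ the error is $\dd(f\,\dd g+fg)$.

By substitution, it suffices to check the identities for $c$ when $f=y_1$ and $g=y_2$. In two variables the forms of degree $3$ vanish, so $1$-forms are computed as in the commutative case. Then $c(f+g)-c(f)-c(g)$ is the differential of the integral polynomial $((f+g)^p-f^p-g^p)/p$, and $c(fg)=f^pc(g)+g^pc(f)$. For $p=2$ the latter equals $D(f)c(g)+D(g)c(f)$, since the term $c(f)c(g)$ occurs twice.
\end{proof}

Define two multilinear polynomials
$$\varphi_1=[z_1z_2z_3z_4,\,z_5],\qquad \varphi_2=z_1\,[[z_2,z_3],z_4]\,z_5 .$$
For any algebra $A$ we view them as linear maps $A^{\ot5}\to A$.

\begin{exmpl}\label{fs}
Put
$$f_s=\Bigl(\prod_{i=1}^s y_{2i-1}^{p-1}y_{2i}^{p-1}[y_{2i-1},y_{2i}]\Bigr)y_0^{p-1},\qquad \mathbf f_1=f_s\ot1\ot1\ot1\ot y_0 .$$
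Then $\varphi_1(\mathbf f_1)+\varphi_2(\mathbf f_2)=0$ for some $\mathbf f_2\in\Z\fr Y^{\ot5}$. Indeed, modulo the image of $\varphi_2$ commutators are central, and $[x,z][y,x]\equiv[[xy,x],z]\equiv0$. So each $x^{p-1}y^{p-1}[x,y]$ is central, and $[f_s,y_0]\equiv0$. On the other hand,
$$\psi(f_s)\,\dd y_0=c(y_1)\cdots c(y_{2s})\,c(y_0)$$
has a nonzero class of Cartier degree $2s+1$.
\end{exmpl}

\section{Weighted quivers of matrix algebras}\label{s:quivers}

\subsection{Definition}

\begin{defn}
A {\bf weighted quiver} is a quiver $Q$ with finitely many vertices $v$, each carrying a positive integer $w_v$. Paths are read from left to right. A representation of dimension vector $(m_v)$ assigns an $m_u\times m_v$ matrix to each arrow $u\to v$, and its {\bf size} is $\sum w_vm_v$.

For an integral domain $R$, let $\id_n(RQ)$ be the set of elements of the path algebra $RQ$ which vanish in all representations of size at most $n$, over the algebraic closure of the fraction field of $R$.
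\end{defn}

Let $B(RQ)$ be the algebra of block matrices whose $(u,v)$ block is a $w_u\times w_v$ matrix over $e_uRQe_v$. We identify $e_uRQe_v$ with the upper left entry of that block. A representation of $Q$ of size $n'$ gives a homomorphism from $B(RQ)$ to $n'\times n'$ matrices. Hence, when an identity of $\M_n$ is evaluated on $B(RQ)$, all entries of the result lie in $\id_n(RQ)$. Our first aim is the converse.

\subsection{Lifting identities}

Let $R$ be the localization of $\Z[\lambda]$ at the prime ideal generated by $p$, and let $K$ be the algebraic closure of its fraction field. The powers of $\lambda$ and their differences are units of $R$. For an $R$-algebra $A$ and a finite set $Z$, write $A\fr Z$ for the free product of $A$ and $R\fr Z$. Let $\id_n(A\fr Z)$ be the common kernel of its representations over $K$ of dimension at most $n$.

\begin{lem}\label{special}
Let $A$ be a finite module over a central polynomial subring $R[t]$, and let $(\rho_v):A\to\prod_v\M_{w_v}(R[t])$ be a homomorphism of $R[t]$-algebras which becomes an isomorphism when $t$ is inverted. Assume that, in each dimension, the representations of $A$ over $K$ in which $t$ is diagonalizable are Zariski dense. Let $q=\prod_i(t-\lambda_i)$, where the $\lambda_i$ and their differences are units of $R$, and put $S=A/qA$. Then the map $\id_n(A\fr Z)\to\id_n(S\fr Z)$ is onto.
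\end{lem}

\begin{proof}
Let $g\in\id_n(S\fr Z)$, which we may take homogeneous of degree $j$ in $Z$. The part $M$ of $A\fr Z$ of degree $j$ is a finite sum of copies of $A^{\ot(j+1)}$. It is a finite module over $R[t_0,\dots,t_j]$, where $t_l$ acts as $t$ on the $l$-th factor. Hence it is finite over the Noetherian ring $L$ of symmetric polynomials in the $t_l$.

For each list $v_1,\dots,v_s$ with $\sum w_{v_i}\le n$, represent $A$ by $\bigoplus_i\rho_{v_i}|_{t=\tau_i}$, where the $\tau_i$ are indeterminates, and send $Z$ to generic matrices. Fix a matrix position and a monomial of degree $j$ in the generic entries, and take its coefficient. Each contribution comes from a walk $i_0,\dots,i_j$ through the diagonal blocks, on which $t_l$ acts as $\tau_{i_l}$. The multiset $\{i_0,\dots,i_j\}$ is the same for all contributions: $i_0$ is given by the position, and the others by the column indices in the monomial. So the coefficient is an $L$-linear map from $M$ to the finite $L$-module $R[\tau_{i_0},\dots,\tau_{i_j}]$. Let $\beta:M\to M'$ be the direct sum of these finitely many maps.

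Complete at the ideal of $L$ generated by the elementary symmetric functions of $q(t_0),\dots,q(t_j)$. This is the same as completing at the $q(t_l)$ in $M$, and at the $q(\tau_{i_l})$ in $M'$. The $q$-adic completion of $A$ is $\prod_{v,i}\M_{w_v}(R[[t-\lambda_i]])$, which contains $S$ as the constant matrices. Thus $g$ defines an element $\hat g\in\hat M$. Every component of $\hat\beta(\hat g)$ is a coefficient of the value of $g$ in a representation of $S$ of dimension at most $n$, so $\hat\beta(\hat g)=0$.

The element $T=t_0\cdots t_j\in L$ acts invertibly on both completions, so $T^{-1}\hat g\in\ker\hat\beta$. Completion is exact. Hence there is $h\in\ker\beta$ congruent to $T^{-1}\hat g$ modulo the $q(t_l)$, and $Th$ maps to $g$.

Finally, a representation of $A$ in which $t$ is diagonalizable is the direct sum of $\ker t$ and of representations $\rho_v|_{t=\tau}$. The factor $T$ kills every walk through $\ker t$, and the remaining walks sum to zero because $Th\in\ker\beta$. By density, $Th\in\id_n(A\fr Z)$.
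\end{proof}

\begin{prop}\label{lift}
Every $g\in e_u\id_n(RQ)e_v$ is an $R$-linear combination of values on $B(RQ)$ of identities of $\M_n(\Z)$.
\end{prop}

\begin{proof}
Let $S=\prod_v\M_{w_v}(R)\subseteq B(RQ)$, and take a variable $z_\alpha\in Z$ for each arrow $\alpha$ occurring in $g$. Replacing each vertex idempotent by its upper left matrix unit, and $\alpha:u'\to v'$ by $e_{11}^{(u')}z_\alpha e_{11}^{(v')}$, turns $g$ into an element $g'\in\id_n(S\fr Z)$. It specializes back to $g$.

Let $A$ be the product, over $v$, of the path algebras of oriented cycles of length $w_v$, and let $t$ be the sum of all closed paths going once around a cycle. Send the arrows of a cycle of length $w$ to $e_{12},\dots,e_{w-1,w},te_{w1}$. This defines $\rho_v$, and $A/(t-1)A=S$. In a general representation of a cycle, $t$ is invertible with distinct eigenvalues at a vertex of least dimension. The summand on which $t$ is nilpotent then vanishes at that vertex, so $t$ is zero on it. Thus $t$ is diagonalizable, and Lemma~\ref{special} lifts $g'$ to $\id_n(A\fr Z)$.

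Let $S_0\subseteq S$ be the diagonal subalgebra, whose primitive idempotents are the vertices of the cycles. Send each arrow $i\to i'$ of the cycles to $e_ize_{i'}$, where $z$ is a new variable. We get an element of $\id_n(S_0\fr{z,Z})$, which specializes to $g'$ when $z$ is the sum of the cyclic permutation matrices.

Now $S_0=R[t]/(q)$ for a suitable $q$, so a second application of Lemma~\ref{special} lifts this element to $\id_n(R\fr{t,z,Z})$. The result is an ordinary identity of $\M_n$ over $R$. Since $R$ is flat over $\Z$, it is an $R$-linear combination of identities of $\M_n(\Z)$.
\end{proof}

\subsection{Identities in boundedly many variables}

Suppose that $Q$ has a vertex $\mathbf b$ carrying the loops $Y$, and only finitely many other arrows, which we call {\bf skeleton arrows}. Fix another vertex $\mathbf 0$ and a multidegree $\delta$ in the skeleton arrows. Let $\cS\subseteq FQ$ be the span of the closed paths at $\mathbf 0$ of multidegree $\delta$. Substitutions act on $\cS$ and preserve $\cS\cap\id_n(FQ)$.

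\begin{lem}\label{bounded}
For each $e$ there is a number $\nu$ with the following property. Suppose that $g\in\cS$ lies in the ideal of $B(FQ)$ generated by the values of the identities of $\M_n(F)$ in $e$ variables. Then $g$ is a linear combination of images under substitution of elements of $\cS\cap\id_n(FQ)$, each involving at most $\nu$ of the loops.
\end{lem}

\begin{proof}
The element $g$ is a sum of entries of matrices $b\,f(b_1,\dots,b_e)\,b'$, where $f$ is an identity. Let $Q'$ have the same weighted vertices as $Q$, and one arrow for each entry of $e+2$ block matrices; call the number of arrows $e'$. Each summand has the form $\phi(f')$, where $f'\in\id_n(FQ')$ and $\phi:FQ'\to FQ$ is a homomorphism fixing the vertices.

For an arrow $\alpha$ of $Q'$, write $\phi(\alpha)$ as a part free of skeleton arrows plus a combination of paths containing skeleton arrows. If $\alpha$ is a loop at $\mathbf b$, replace the first part by a new loop from $Y$. In each of the paths, replace the word in $Y$ at each visit to $\mathbf b$ by a new loop, and replace the coefficient of the path by a scalar parameter. This gives a homomorphism $\phi'$, from which $\phi$ is recovered by a substitution and a choice of the parameters.

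Since $F$ is infinite, the component of multidegree $\delta$ of each coefficient of $\phi'(f')$, as a polynomial in the parameters, lies in $\id_n(FQ)$. Such a component involves at most $|\delta|$ of the paths, each with at most $|\delta|$ skeleton arrows. So $\nu=e'+|\delta|(|\delta|+1)$ will do.
\end{proof}

\section{Matrix multiplication as a linear system}

Put $k=5p$ and $N=k+p$, and divide $[k]$ into five consecutive {\bf blocks} of length $p$. Let $E$ be the space of column vectors of length $p$. For $\sigma\in S_k$ define
$$P_\sigma(v_1\ot\cdots\ot v_k)=v_{\sigma(1)}\ot\cdots\ot v_{\sigma(k)} .$$
Let $\cD$ be the ring of formal sums $\sum f_\sigma P_\sigma$ with $f_\sigma\in F\fr Y^{\ot k}$, where $P_\sigma$ moves past a tensor by permuting its factors. We also use the same ring over $\Z$. When $Y$ is specialized to $p\times p$ matrices, $\cD$ acts on $E^{\ot k}$. We say that a relation in $\cD$ holds {\bf on $E$} if it holds under all such specializations.

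\subsection{Blocks}

On one block, put $\Alt=\sum_{\sigma\in S_p}\sgn(\sigma)P_\sigma$. Then $\Alt(v_1\ot\cdots\ot v_p)=\det(v_1,\dots,v_p)\,\varepsilon$ for a fixed tensor $\varepsilon$. For a matrix or a polynomial $A$, put $\iota(A)=\Alt\cdot(A\ot1\ot\cdots\ot1)$. For a matrix this is $\varepsilon$ times the form
$$\langle A\mid v_1,\dots,v_p\rangle=\det(Av_1,v_2,\dots,v_p).$$
By a dimension count, these are all the multilinear forms that are alternating in the last $p-1$ arguments.

Over $F$, let $\kappa:\End(E^{\ot p})\to\End(E)$ be the partial trace over the last $p-1$ factors, divided by $(p-1)!$. Over $\Z$ the partial trace of $\Alt$ is a scalar matrix of trace $p!$, so $\kappa\iota(A)=A$. Also, $\kappa$ sends $(f_1\ot\cdots\ot f_p)P_\sigma$ to a product of traces and a polynomial, which is an element of $\cC$.

\begin{lem}\label{cramer}
For $l=1,2$ there is an integral combination $\zeta_l$ of the $P_\sigma$ such that, for all $p\times p$ matrices $A_i$ over any commutative ring,
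$$\bigl(\iota(A_1)\ot\cdots\ot\iota(A_5)\bigr)\zeta_l=\iota\bigl(\varphi_l(A_1,\dots,A_5)\bigr)\ot\iota(1)^{\ot4}.$$
\end{lem}

\begin{proof}
Right multiplication by $P_\sigma$ permutes the arguments of the forms. In particular we can interchange two blocks. Expanding $A'v_1$ in terms of $v'_1,\dots,v'_p$ by Cramer's rule gives
\begin{multline*}
\langle AA'\mid v_1,\dots,v_p\rangle\,\langle 1\mid v'_1,\dots,v'_p\rangle\\
=\sum_{j=1}^p(-1)^{j-1}\langle A\mid v'_j,v_2,\dots,v_p\rangle\,\langle A'\mid v_1,v'_1,\dots,\widehat{v'_j},\dots,v'_p\rangle .
\end{multline*}
So we can also pass from $\iota(A)\ot\iota(A')$ to $\iota(AA')\ot\iota(1)$. These two operations produce every multilinear monomial.
\end{proof}

The system to be imposed has two unknowns:
\begin{equation}\label{system}
u_1\zeta_1+u_2\zeta_2=0,\qquad u_l(1+P_\tau)=0\quad(l=1,2).
\end{equation}
Here $\tau$ runs over the transpositions of two of the last $p-1$ positions in a block. There are no such $\tau$ when $p=2$.

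\subsection{Elementary systems}

View $S_k$ inside $S_N$, and let $H\cong S_{p+1}$ be the group of permutations of $\{k,k+1,\dots,N\}$. Note that $H\cap S_k=1$.

\begin{defn}
An {\bf elementary system} has finitely many unknowns $u_i$, each with a {\bf base point} $\pi_i\in S_N$. The unknown $u_i$ defines a function $U_i$ on $S_N$ by
$$U_i(\pi_ih\sigma)=\sgn(h)\,u_iP_\sigma^{-1}\qquad(h\in H,\ \sigma\in S_k),$$
and $U_i=0$ outside $\pi_iHS_k$. There are finitely many equations, each of the form
\begin{equation}\label{elem}
\sum_{i\in I_q}U_i(\pi^q)=0,
\end{equation}
where $I_q$ is a set of indices and $\pi^q\in S_N$.
\end{defn}

\begin{lem}\label{reduce}
There is an elementary system, with $\pi_1=\pi_2=1$, whose solutions are exactly the following: $(u_1,u_2)$ solves \eqref{system}, and each other unknown is a fixed integral combination of the $u_1P_\sigma$ and $u_2P_\sigma$.
\end{lem}

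\begin{proof}
Unknowns with base point $1$ can be subjected to any equation $\sum_{i\in I}u_i=0$. In particular we can introduce negatives, copies and sums of such unknowns.

Let $\tau=(j,k)$ with $j<k$, and let $h=(k,k+1)\in H$, so that $(h\tau)^3=1$. Given an unknown $u^{(0)}$ with base point $1$, introduce $u^{(l)}$ with base point $(h\tau)^l$ for $l=1,2,3$. The equation $U^{(l-1)}+U^{(l)}=0$ at the point $(h\tau)^l$ says that $u^{(l)}=u^{(l-1)}P_\tau$. So $u^{(3)}=u^{(0)}P_\tau$, and its base point is again $1$. These transpositions generate $S_k$, so every equation of \eqref{system} can be built up in this way.
\end{proof}

Fix such a system. Give each unknown an {\bf address} $\gamma_i\in\{0,1\}^\ell$, whose $q$-th coordinate, for each equation $q$, is $1$ exactly when $i\in I_q$. Add further coordinates so that the addresses are distinct and $\ell\ge2$. For an equation $q$, let $\gamma^q\in\{0,1,\infty\}^\ell$ have $1$ in place $q$ and $\infty$ elsewhere.

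\begin{defn}
A pair $(\pi,\gamma)\in S_N\times\{0,1,\infty\}^\ell$ is {\bf admissible} if the following hold.
\begin{enumerate}
\item[(A1)] If $\gamma\in\{0,1\}^\ell$, then $\gamma=\gamma_i$ for some $i$, and $\pi([k])\supset\pi_i([k-1])$. (The inclusion means that $\pi\in\pi_iHS_k$.)
\item[(A2)] If $\gamma=\gamma^q$, then $\pi([k])\ne\pi^q([k])$.
\item[(A3)] If $\gamma=\gamma_1$ or $\gamma=\gamma_2$, then $\pi([jp])=[jp]$ for $j=1,2,3,4$.
\end{enumerate}
\end{defn}

\section{Construction of the quiver}

Our quiver consists of a base vertex $\mathbf 0$ and of {\bf nodes}. Each node has equally many incoming arrows, called its {\bf rows}, and outgoing arrows, called its {\bf columns}. A {\bf routing} of a node is a bijection from its rows to its columns.

\begin{exmpl}
Take one node, with an arrow $x$ from $\mathbf 0$, an arrow $o$ to $\mathbf 0$, and a loop $z$. One routing gives the path $xzo$. The other gives the path $xo$ and a closed loop. It would represent $xo\cdot\operatorname{tr}z$, and there is no such element in the path algebra.
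\end{exmpl}

\subsection{The main node, registers and selectors}

The {\bf main node} has $N$ rows and $N$ columns, and is made of seven vertices $\mathbf a_1,\dots,\mathbf a_5,\mathbf b,\mathbf c$. The rows in the $j$-th block of $[k]$ enter $\mathbf a_j$. There are arrows $W_j:\mathbf a_j\to\mathbf b$, the loops $Y$ at $\mathbf b$, and an arrow $V:\mathbf b\to\mathbf c$. The rows $k+1,\dots,N$ enter $\mathbf c$, and all $N$ columns leave $\mathbf c$. A routing of this node is an element $\pi\in S_N$. Every other node will be a single vertex.

There are $\ell$ {\bf registers}, each with three rows and with three columns named $0,1,\infty$. The columns to which their first rows are routed form a vector $\gamma\in\{0,1,\infty\}^\ell$.

Divide the rows of these nodes into six {\bf stages}. Stage $1$ consists of the first block and the first rows of the registers. Stage $j$ is the $j$-th block, for $2\le j\le5$. Stage $6$ consists of all remaining rows. For $j\le5$, let $J_j$ be the set of columns to which the rows of stages $1,\dots,j$ are routed. Then $J_j$ records exactly $\gamma$ and $\pi([jp])$. Hence there are nonempty families $\mathcal J_j$, each consisting of sets of size $jp+\ell$, such that
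$$(\pi,\gamma)\text{ is admissible}\iff J_j\in\mathcal J_j\text{ for }j=1,\dots,5.$$

There are five {\bf selectors}. The $j$-th has a row $x_{j,J}$ for each $J\in\mathcal J_j$, and one of its columns is distinguished and called $t_j$. We declare that $x_{j,J}$ {\bf waits for} each column in $J$, and that each row of a stage greater than $j$ waits for $t_j$.

Given a routing of all nodes defined so far, draw an edge from each row to the column to which it is routed, and from each column to all rows that wait for it. Call the routing {\bf live} if this directed graph has no cycle.

\begin{lem}\label{live}
A routing of the main node and the registers extends to a live routing if and only if $(\pi,\gamma)$ is admissible.
\end{lem}

\begin{proof}
In a live routing, let $x_{j,J}$ be routed to $t_j$. If a row of stage greater than $j$ were routed to a column of $J$, we would have a cycle through that column, $x_{j,J}$ and $t_j$. So $J\subseteq J_j$, and the two sets have the same size. Thus $J_j\in\mathcal J_j$.

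Conversely, route $x_{j,J_j}$ to $t_j$, and complete arbitrarily. List the rows of stage $1$, their columns, $x_{1,J_1}$, $t_1$, then the rows of stage $2$, their columns, $x_{2,J_2}$, $t_2$, and so on through stage $6$ and its columns. Finish with the remaining rows and then the remaining columns of the selectors. Every edge goes forward in this list.
\end{proof}

\subsection{Gates}

For each pair $(o,x)$ such that $x$ waits for $o$, add two vertices $\mathbf g_{o,x}$ and $\mathbf g'_{o,x}$, called {\bf gates}. Now join the nodes by the following paths, all of whose arrows are distinct:
\begin{itemize}
\item for each column $o$ above, a path which starts with $o$, passes through the gates $\mathbf g_{o,x}$ in some order, and ends at $\mathbf 0$;
\item for each row $x$ above, a path which starts at $\mathbf 0$, passes through the gates $\mathbf g'_{o,x}$ in some order, and ends with $x$;
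\item for each waiting pair, a path $\mathbf 0\to\mathbf g_{o,x}\to\mathbf g'_{o,x}\to\mathbf 0$.
\end{itemize}
We call the arrows of these paths {\bf links}. Each gate is a node with two rows and two columns. Its routing is {\bf straight} if it follows the paths just listed, and {\bf switched} otherwise. This completes the quiver $Q$.

A routing of all nodes divides the links into paths from $\mathbf 0$ to $\mathbf 0$ and {\bf closed loops}, which avoid $\mathbf 0$.

\begin{lem}\label{gates}
A routing of the nodes other than the gates is live if and only if no routing of the gates produces a closed loop.
\end{lem}

\begin{proof}
The gates alone support no cycle. Starting from a column $o$ and moving through gates only, one can reach just $\mathbf 0$ and the rows that wait for $o$. So a closed loop gives a cycle in our directed graph. Conversely, given a simple cycle in that graph, switch the two gates of each waiting pair on it and leave the other gates straight. This produces a closed loop.
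\end{proof}

\subsection{Weights}

We assign a level and a {\bf reference dimension} to each vertex.
$$\begin{array}{c|ccccccc}
\text{vertex}&\mathbf c&\mathbf a_j&\text{register}&\mathbf b&\text{selector}&\text{gate}&\mathbf 0\\ \hline
\text{level}&1&2&2&3&4&5&6\\
\text{reference dimension}&p&p&2&p&1&2&1
\end{array}$$
Let $\mu$ be at least $pk$ and at least the number of rows of every node. Choose the weights so that each exceeds $\mu$ times the sum of the weights of all vertices of lower level. Let $n$ be the size of the reference dimension vector. Since the weight of $\mathbf 0$ can be increased at will, {\it every} $n$ beyond some $n_0(p)$ is obtained in this way. Two properties of the weights are immediate.

\begin{enumerate}
\item[(W1)] Suppose that a dimension vector has size at most $n$ and is not the reference vector. Then some vertex has less than its reference dimension, while all vertices of higher level have their reference dimensions.
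\item[(W2)] Start from the reference vector, decrease one dimension by $1$, and give the vertices of lower level any dimensions up to $\mu$. Then the size is at most $n$.
\end{enumerate}

\subsection{Evaluating paths}

Let $\cS$ be the span of the closed paths at $\mathbf 0$ which use each link once, each $W_j$ exactly $p$ times, and $V$ exactly $k$ times. Such a path determines a routing $\theta$ of all nodes, without closed loops. It also determines a tensor $f_1\ot\cdots\ot f_k$, where $f_i$ is the word in $Y$ traversed after row $i$ of the main node. Every routing without closed loops occurs, with any words.

Collecting terms, each $g\in\cS$ has {\bf coefficients} $g(\theta)\in F\fr Y^{\ot k}$, and $g(\theta)=0$ whenever $\theta$ has a closed loop.

Consider a representation with $m_{\mathbf 0}=1$. As $g$ is linear in each link, we may assume that each link is a column vector times a row vector, the factors at $\mathbf 0$ being $1$. In this way each row of a node carries a row vector, and each column carries a column vector. Write $x_i$ and $o_i$ for the vectors at the main node. For any other node $v$, let $\fr\theta_v$ be the product of the scalars $xo$, where the row $x$ is routed to the column $o$. Put
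$$X=\bigotimes_{i\le k}x_iW_{\lceil i/p\rceil},\qquad O_\pi=\Bigl(\bigotimes_{i\le k}Vo_{\pi(i)}\Bigr)\prod_{i>k}x_io_{\pi(i)} .$$
Then the value of $g$ is
\begin{equation}\label{value}
\sum_\theta X\,g(\theta)\,O_{\pi}\prod_v\fr\theta_v ,
\end{equation}
where $\pi$ is the routing of the main node in $\theta$. Note that $O_{\pi\sigma}=P_\sigma O_\pi$ for $\sigma\in S_k$.

We shall use the following choices of standard basis vectors at a node $v$. If $m_v$ is at least the number of rows, we can single out any one routing. If $m_v=1$, all routings contribute the same factor. At a register of dimension $2$, we can single out the routings which send the first row to a given column.

Finally, put
\begin{equation}\label{G}
G(\pi,\gamma)=\sum_{\sigma\in S_k}\ \sum_\theta g(\theta)P_\sigma\ \in\cD,
\end{equation}
where $\theta$ runs over the routings with straight gates, main routing $\pi\sigma$, and register vector $\gamma$. Then
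\begin{equation}\label{equiv}
G(\pi\sigma,\gamma)=G(\pi,\gamma)P_\sigma^{-1}\qquad(\sigma\in S_k).
\end{equation}

\section{The identities of the quiver}

\subsection{Identities give solutions}

\begin{prop}\label{upper}
Let $g\in\cS\cap\id_n(FQ)$, and put $u_l=G(1,\gamma_l)$ for $l=1,2$. Let $u_l^\circ$ be the sum of those terms of $u_l$ for which $\sigma$ preserves each block. Then the following hold on $E$: we have $u_l=u_l^\circ$; the image of $u_l$ lies in $F\varepsilon^{\ot5}$; and $(u_1,u_2)$ solves \eqref{system}.
\end{prop}

\begin{proof}
We apply \eqref{value} to four kinds of dimension vectors. The first three are permitted by (W2). Dimensions that are not mentioned have their reference values.

{\it Step 1: one gate has dimension $1$.} Make the registers and selectors large enough to single out any routing, and take $m_{\mathbf c}=N$ and $m_{\mathbf b}=pk$. Let $Y$ act on $E\ot F^k$ through the first factor. The vectors $x_iW_{\lceil i/p\rceil}$ and $Vo_i$ are now arbitrary. Given $\pi$, choose the $x_i$ with $i>k$ so as to single out the coset $\pi S_k$. For $i\le k$, take $x_iW_{\lceil i/p\rceil}\in E^*\ot e_i^*$ and $Vo_{\pi(i)}\in E\ot e_i$. This singles out $\pi$ itself.

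We conclude that $g(\theta)+g(\theta')=0$ on $E$, whenever $\theta$ and $\theta'$ differ at just one gate. By Lemmas~\ref{gates} and~\ref{live}, $g(\theta)=0$ on $E$ unless $(\pi,\gamma)$ is admissible. In view of (A3), this gives $u_l=u_l^\circ$. Conditions (A1) and (A2) depend only on the coset $\pi S_k$, so $G(\pi,\gamma)=0$ on $E$ when either of them fails.

In the remaining steps we single out the straight routing at each gate. The selectors have dimension $1$, so their routings are summed, as in \eqref{G}.

{\it Step 2: one register has dimension $1$, and $m_{\mathbf c}=N$.} We find that the sum of $G(\pi,\gamma)$ over the three values of the corresponding coordinate of $\gamma$ is zero on $E$. Apply this to each coordinate of $\gamma^q$ equal to $\infty$, and use (A1) and (A2). We obtain
\begin{equation}\label{sums}
0=G(\pi^q,\gamma^q)=(-1)^{\ell-1}\sum_{i\in I_q}G(\pi^q,\gamma_i)\qquad\text{on }E.
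\end{equation}

{\it Step 3: $m_{\mathbf a_j}=p-1$ and $m_{\mathbf c}=N$.} Now $XG(\pi,\gamma)=0$ whenever the $p$ factors of $X$ in the $j$-th block are linearly dependent. So the image of $G(\pi,\gamma)$ is alternating in that block. Letting $j$ vary, the image lies in $F\varepsilon^{\ot5}$.

{\it Step 4: the reference vector.} Single out $\gamma=\gamma_i$. By (A1), only the distinct cosets $\pi_ihS_k$ with $h\in H$ contribute. Since $X$ is an arbitrary product of row vectors,
$$\sum_{h\in H}G(\pi_ih,\gamma_i)\,O_{\pi_ih}=0 .$$
Renumber the columns so that $\pi_i=1$. The vectors $o_1,\dots,o_{k-1}$ occur only in the first $k-1$ tensor factors. When the $p\times p$ matrix $V$ is invertible, we may therefore replace $Vo_1,\dots,Vo_{k-1}$ by arbitrary vectors $v_1,\dots,v_{k-1}\in E$. The resulting equation is linear in $V$, so it holds for all $V$. Take $V=v_kx'$, where $x'$ is a row vector. Then
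$$\sum_{h\in H}G(h,\gamma_i)(v_1\ot\cdots\ot v_k)\cdot x'o_{h(k)}\prod_{j>k}x_jo_{h(j)}=0 .$$
There are $p+1$ row vectors and $p+1$ column vectors here, in dimension $p$. Assigning standard basis vectors, with exactly one repetition, singles out any two elements of $H$ that differ by a transposition. Restoring the numbering, we get $G(\pi_ih,\gamma_i)=\sgn(h)\,G(\pi_i,\gamma_i)$ on $E$.

Together with \eqref{equiv}, this says that $G(\,\cdot\,,\gamma_i)$ is the function $U_i$ defined by $u_i=G(\pi_i,\gamma_i)$. So \eqref{sums} is the elementary system, and Lemma~\ref{reduce} applies.
\end{proof}

\subsection{Solutions give identities}

\begin{prop}\label{lower}
Suppose that $\mathbf f_1,\mathbf f_2\in\Z\fr Y^{\ot5}$ and $\varphi_1(\mathbf f_1)+\varphi_2(\mathbf f_2)=0$. Then there is $g\in\cS$ with integer coefficients such that $g\in\id_n(\Z Q)$ and $G(1,\gamma_1)=\iota^{\ot5}(\mathbf f_1)$.
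\end{prop}

\begin{proof}
Here $E$ is taken over an algebraically closed field of characteristic $0$. By Lemma~\ref{cramer}, the elements $u_l=\iota^{\ot5}(\mathbf f_l)$ solve \eqref{system} on $E$. Define the other $u_i\in\cD$ by the formulas of Lemma~\ref{reduce}, so that \eqref{elem} holds on $E$. Each $u_i$ has $\Alt^{\ot5}$ as a left factor in $\cD$.

Put $G(\pi,\gamma_i)=U_i(\pi)$, and $G(\pi,\gamma)=0$ for all other $\gamma\in\{0,1\}^\ell$. Extend $G$ to $\{0,1,\infty\}^\ell$ by requiring that the sum over each coordinate be zero. Then \eqref{equiv} holds.

Suppose that $\pi([k])=\pi^q([k])$. Then $\pi=\pi^qh\sigma$, where $\sigma\in S_k$ and $h$ fixes $[k]$ pointwise. Since $h$ lies in $H$ and commutes with $S_k$, we have
$$G(\pi,\gamma^q)=\pm\sum_{i\in I_q}U_i(\pi^q)P_\sigma^{-1},$$
which is zero on $E$. Redefine all these values to be $0$ in $\cD$. This preserves \eqref{equiv} and changes nothing on $E$.

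Let $g(\pi,\gamma)$ be the coefficient of $P_1$ in $G(\pi,\gamma)$. If it is nonzero, then $(\pi,\gamma)$ is admissible. Indeed, (A1) and (A2) hold by construction, and (A3) holds because $u_1,u_2$ involve only permutations preserving the blocks, while $H$ fixes $[4p]$ pointwise.

For each register, fix one routing for each of the three possible destinations of its first row. Each $(\pi,\gamma)$ with $g(\pi,\gamma)\neq0$ then defines a routing of the main node and the registers, which we extend to a live routing by Lemma~\ref{live}. Extend it further in all possible ways to the gates. By Lemma~\ref{gates}, no closed loop arises. So there is $g\in\cS$ with
$$g(\theta)=(-1)^{\text{number of switched gates}}\,g(\pi,\gamma)$$
for these routings $\theta$, and $g(\theta)=0$ for all others. By \eqref{equiv}, formula \eqref{G} gives back our function $G$.

It remains to show that $g$ vanishes in every representation of size at most $n$. Our paths visit every vertex, so we may assume that all dimensions are positive. Then $m_{\mathbf 0}=1$ by (W1), and \eqref{value} applies. If some gate has dimension $1$, its two routings cancel. Otherwise, by (W1), the gates and selectors have their reference dimensions, and the value of $g$ is a multiple of
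\begin{equation}\label{last}
\sum_\gamma\ \prod_{\text{registers }v}\fr\gamma_v\sum_{\pi\in S_N/S_k}X\,G(\pi,\gamma)\,O_\pi .
\end{equation}
Here $\fr\gamma_v$ depends only on the coordinate of $\gamma$ belonging to $v$.

If $m_{\mathbf b}<p$, or if some $m_{\mathbf a_j}<p$, then $X\Alt^{\ot5}=0$ and \eqref{last} vanishes. So we may assume that $m_{\mathbf b}=p$. If some register has dimension $1$, then \eqref{last} vanishes because the sums over its coordinate are zero on $E$. In the remaining case, (W1) gives $m_{\mathbf c}\le p$. The inner sum in \eqref{last} is then a linear combination of the expressions
$$\sum_{h\in H}\sgn(h)\,Xu_i\,O_{\pi_ih}.$$
Each of these is multilinear and alternating in the $p+1$ vectors $o_{\pi_i(k)},\dots,o_{\pi_i(N)}$, and so is zero.
\end{proof}

\section{Failure of the finite basis property}

\begin{thm}\label{main}
Let $F$ be an infinite field of characteristic $p$, and let $n\ge n_0(p)$. For every $e$, some identity of $\M_n(\Z)$ is not a consequence, over $F$, of the identities of $\M_n(F)$ in $e$ variables.
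\end{thm}

\begin{proof}
Suppose that all identities of $\M_n(\Z)$ are such consequences. This remains true when the infinite field $F$ is enlarged. So we may assume that $F$ contains the residue field $\mathbb F_p(\lambda)$ of the ring $R$ of Section~\ref{s:quivers}. Let $Q$ be our quiver, weighted for the given $n$, and take $\nu$ from Lemma~\ref{bounded}.

For $g\in\cS$, form $u_1^\circ$ and $u_2^\circ$ as in Proposition~\ref{upper}. Applying $\kappa$ to each block gives elements $\mathbf h_l=\kappa^{\ot5}(u_l^\circ)$ of $\cC^{\ot5}$. Writing $\mathbf h_1=\sum a_1\ot\cdots\ot a_5$, define
$$\Theta(g)=\sum\psi(a_1a_2a_3a_4)\,\dd\psi(a_5)\in\Omega .$$
The map $\Theta:\cS\to\Omega$ is linear, and it commutes with substitutions by Lemma~\ref{psi}.

We claim that $\Theta(g)$ is closed when $g\in\id_n(FQ)$. By Proposition~\ref{upper}, each value of $u_l$ is $\varepsilon^{\ot5}$ times a form which is alternating in the last $p-1$ arguments of each block. Thus it lies in $\iota(\End E)^{\ot5}$. Since $\kappa\iota=1$, it follows that $u_l=\iota^{\ot5}(\mathbf h_l)$ on $E$. The first equation of \eqref{system} and Lemma~\ref{cramer} now give
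$$\varphi_1(\mathbf h_1)+\varphi_2(\mathbf h_2)=0\quad\text{in }\cC .$$
By Lemma~\ref{psi}, $\varphi_2$ vanishes on $\cG$, and
$$\dd\Theta(g)=\sum\bigl[\psi(a_1a_2a_3a_4),\psi(a_5)\bigr]=\psi(\varphi_1(\mathbf h_1))=0 .$$
This proves the claim.

Choose $s$ with $2s+1>\nu$, and let $g$ be the element which Proposition~\ref{lower} provides for Example~\ref{fs}. Then $\mathbf h_1$ is the image of $\mathbf f_1$, so
$$\Theta(g)=c(y_1)\cdots c(y_{2s})\,c(y_0),$$
whose class is nonzero of Cartier degree $2s+1$.

By Proposition~\ref{lift}, $g$ is a linear combination of values on $B(FQ)$ of identities of $\M_n(\Z)$. By our assumption, Lemma~\ref{bounded} applies to it. So $\Theta(g)$ is a linear combination of images under substitution of closed forms, each involving at most $\nu$ indices. By Lemma~\ref{cartier}, its class has no component of degree $2s+1$. This is a contradiction.
\end{proof}

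\begin{cor}\label{domains}
Let $R$ be an infinite integral domain. If the prime $p$ is not invertible in $R$, then the $R$-algebra $\M_n(R)$ is not finitely based for any $n\ge n_0(p)$. If every prime is invertible in $R$, then every $\M_n(R)$ is finitely based.
\end{cor}

\begin{proof}
Since $R$ is an infinite domain, the identities of $\M_n(R)$ are the polynomials that vanish on generic matrices. They include the identities of $\M_n(\Z)$, and they hold over every commutative $R$-algebra. If $p$ is not invertible, then $R$ maps to an infinite field $F$ of characteristic $p$. The image of a finite basis would be a finite set of identities of $\M_n(F)$ implying all identities of $\M_n(\Z)$, contrary to Theorem~\ref{main}.

If $R\supseteq\Q$, the identities of $\M_n(R)$ are spanned over $R$ by those of $\M_n(\Q)$, which are finitely based by \cite{Ke}.
\end{proof}

Together with \cite{Kr,L}, this shows that the matrix algebras over a field $F$ are all finitely based if and only if $F$ is finite or has characteristic $0$.

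\begin{thebibliography}{BKKS}

\bibitem[BCD]{BCD} Yu.~Bahturin, D.~Martinez Correa and D.~Diniz, {\it Finite basis property for finite graded algebras}, arXiv:2606.17206.

\bibitem[BR]{BR} C.~Bekh-Ochir and S.~A.~Rankin, {\it Examples of associative algebras for which the T-space of central polynomials is not finitely based}, arXiv:0905.1116.

\bibitem[B1]{B1} A.~Belov, {\it Counterexamples to the Specht problem}, Sb. Math. {\bf 191} (2000), 329--340.

\bibitem[B2]{B2} A.~Belov, {\it The local finite basis property and local representability of varieties of associative rings}, Izv. Math. {\bf 74} (2010), 1--126.

\bibitem[BRV1]{BRV1} A.~Belov-Kanel, L.~H.~Rowen and U.~Vishne, {\it Full quivers of representations of algebras}, Trans. Amer. Math. Soc. {\bf 364} (2012), 5525--5569.

\bibitem[BRV2]{BRV2} A.~Belov-Kanel, L.~H.~Rowen and U.~Vishne, {\it Specht's problem for associative affine algebras over commutative Noetherian rings}, Trans. Amer. Math. Soc. {\bf 367} (2015), 5553--5596.

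\bibitem[BKKS]{BKKS} A.~Brand\~ao, P.~Koshlukov, A.~Krasilnikov and \'E.~A.~da Silva, {\it The central polynomials for the Grassmann algebra}, Israel J. Math. {\bf 179} (2010), 127--144.

\bibitem[DP]{DP} C.~De Concini and C.~Procesi, {\it The Invariant Theory of Matrices}, University Lecture Series {\bf 69}, Amer. Math. Soc., 2017.

\bibitem[DO]{DO} J.~A.~De Loera and S.~Onn, {\it All linear and integer programs are slim 3-way transportation programs}, SIAM J. Optim. {\bf 17} (2006), 806--821.

\bibitem[Do]{Do} S.~Donkin, {\it Invariants of several matrices}, Invent. Math. {\bf 110} (1992), 389--401.

\bibitem[Dr]{Dr} V.~Drensky, {\it Finite basis problem for varieties of algebraic systems}, arXiv:2602.18805.

\bibitem[FS]{FS} B.~Feigin and B.~Shoikhet, {\it On $[A,A]/[A,[A,A]]$ and on a $W_n$-action on the consecutive commutators of free associative algebras}, Math. Res. Lett. {\bf 14} (2007), 781--795.

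\bibitem[F]{F} E.~Formanek, {\it Central polynomials for matrix rings}, J. Algebra {\bf 23} (1972), 129--132.

\bibitem[G]{G} A.~V.~Grishin, {\it Examples of T-spaces and T-ideals in characteristic 2 without the finite basis property}, Fundam. Prikl. Mat. {\bf 5} (1999), 101--118.

\bibitem[Ke]{Ke} A.~R.~Kemer, {\it Ideals of Identities of Associative Algebras}, Transl. Math. Monogr. {\bf 87}, Amer. Math. Soc., 1991.

\bibitem[Ko]{Ko} P.~Koshlukov, {\it Basis of the identities of the matrix algebra of order two over a field of characteristic $p\ne2$}, J. Algebra {\bf 241} (2001), 410--434.

\bibitem[Kr]{Kr} R.~L.~Kruse, {\it Identities satisfied by a finite ring}, J. Algebra {\bf 26} (1973), 298--318.

\bibitem[L]{L} I.~V.~L'vov, {\it Varieties of associative rings I}, Algebra and Logic {\bf 12} (1973), 150--167.

\bibitem[R]{R} Yu.~P.~Razmyslov, {\it Identities of Algebras and Their Representations}, Transl. Math. Monogr. {\bf 138}, Amer. Math. Soc., 1994.

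\bibitem[S]{S} I.~F.~dos Santos, {\it On multilinear polynomial identities for $2\times2$ matrices in characteristic $2$}, arXiv:2609.25362.

\bibitem[Sh]{Sh} V.~V.~Shchigolev, {\it Examples of infinitely based T-ideals}, Fundam. Prikl. Mat. {\bf 5} (1999), 307--312.

\bibitem[Va]{Va} F.~Vaccarino, {\it Generalized symmetric functions and invariants of matrices}, Math. Z. {\bf 260} (2008), 509--526.

\bibitem[VL]{VL} M.~R.~Vaughan-Lee, {\it Varieties of Lie algebras}, Quart. J. Math. Oxford {\bf 21} (1970), 297--308.

\bibitem[Ve]{Ve} S.~Venkatesh, {\it Hilbert basis theorem and finite generation of invariants in symmetric tensor categories in positive characteristic}, Int. Math. Res. Not. (2016), 5106--5133.

\bibitem[Z]{Z} A.~N.~Zubkov, {\it On a generalization of the Razmyslov--Procesi theorem}, Algebra and Logic {\bf 35} (1996), 241--254.

\end{thebibliography}

\end{document}
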